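\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cI}{{\cal I}}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\id}{{\rm id}}
\newcommand{\flk}{{\rm flk}}
\newcommand{\low}{{\rm low}}
\newcommand{\e}{\epsilon}
\newcommand{\proof}{\noindent{\it Proof.}\quad}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}

\title{Deformation classes, rigid classes and\\ cohomology of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gelfand--Fuks cohomology provides two kinds of classes of smooth real foliations
for which, to our knowledge, no non-zero example has been found since the 1970s.
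We show that both are non-trivial.
The first is the Fuks--Lodder--Kotschick class of a family of foliations of
codimension one. We detect it on a family of flat circle bundles, which we obtain by
correcting a Lie algebra cycle to an exact cycle of a discrete group of diffeomorphisms.
The second kind consists of the rigid classes of foliations without normal framing.
We find non-zero rigid classes in every codimension $q\ge 7$.
\end{abstract}

\tableofcontents

\section{The classes}

Let $E$ be a closed oriented four-manifold and $P:=\R/\Z$.
Let $(\cF_t)_{t\in P}$ be a smooth family of co-oriented foliations of $E$ of codimension one.
We choose one-forms $\omega_t,\eta_t$, smooth in $t$, with
$T\cF_t=\ker\omega_t$ and $d\omega_t=\eta_t\wedge\omega_t$.
A dot denotes the derivative in $t$.
The form $\eta\wedge\dot\eta\wedge d\eta$ is closed, and its class does not depend on the choices
\cite{gff,fuks,lodder,kotschick}. This is the Fuks--Lodder--Kotschick class. We put
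$$\flk(t):=\int_E\eta_t\wedge\dot\eta_t\wedge d\eta_t\ .$$

\begin{theorem}\label{main1}
There exist a closed oriented three-manifold $Y$ and a smooth family $(\cF_t)_{t\in P}$ of
$C^\infty$-foliations of $Y\times S^1$, transverse to the circles, such that
$\flk(t)\neq0$ for every $t$.
\end{theorem}

Now let $B\Gamma_q$ be the classifying space of smooth Haefliger structures of codimension $q$.
We consider the complex
$$WO_q:=\Lambda(h_i: i\le q\mbox{ odd})\otimes\R[c_1,\dots,c_q]/(\deg>2q),
\quad \deg c_i=2i,\quad dh_i=c_i\ .$$
A Bott connection and a metric connection on the normal bundle define the characteristic map
$H^*(WO_q)\to H^*(B\Gamma_q,\R)$ \cite{bh}. Here $c_i$ goes to the Chern polynomial in the
curvature of the Bott connection, and $h_i$ goes to its transgression between the two connections.

Let $I=(i_1<\dots<i_s)$ be non-empty, and let $|J|$ be the sum of the entries of $J$.
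The monomial $h_Ic_J$ is a cocycle if $i_1+|J|>q$. It is called {\it rigid} if $i_1+|J|>q+1$.
By \cite{heitsch} rigid classes are constant in smooth families of foliations.

\begin{theorem}\label{main2}
Let $q=m+2n$ with $m,n\ge1$. Consider the cocycles $h_Ic_J$ such that the entries of $I$ lie in
$[3,m]$, the entries of $J$ are even and at most $2n$, and $|J|\le m$.
Their classes are linearly independent in $H^*(B\Gamma_q,\R)$.
For every $q\ge7$ there is a closed manifold with a smooth foliation of codimension $q$
on which a rigid class of $H^*(WO_q)$ is non-zero.
\end{theorem}

Theorem \ref{main2} is proved in Section \ref{rigid}.
The proof of Theorem \ref{main1} occupies Sections \ref{group}--\ref{circle}.
Group homology is always that of the discrete group, with integral coefficients.

\section{Computation of rigid classes}\label{rigid}

Let $H$ be the group of all diffeomorphisms of $\R^q=\R^m\times\C^n$ of the form
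$$(v,z_1,\dots,z_n)\mapsto(gv+u,\ e^{2\pi i\varphi_1(v)}z_1,\dots,e^{2\pi i\varphi_n(v)}z_n)\ ,$$
where $g\in SL(m,\Q)$, $u\in\Q^m$, and the $\varphi_a$ are affine functions with rational
coefficients. The constant $\varphi_a$ form a central subgroup $(\Q/\Z)^n$, which is acyclic over $\R$.
The quotient is $SL(m,\Q)\ltimes V$ with $V:=\Q^m\oplus((\Q^m)^*)^n$.

Let $\bar h_i\in H^{2i-1}(H,\R)$, $i$ odd, be the classes of the flat bundle defined by $g$.
We have $\bar h_1=0$.
The coordinate $z_a$ defines an equivariant hermitean line bundle $L_a$ over $\R^m$.
Let $x_a\in H^2(H,\R)$ be its Chern class.

\begin{lem}\label{inj}
The products $\bar h_Ix^\alpha$ with $I\subset[3,m]$ and $|\alpha|\le m$ are linearly independent.
If $|\alpha|>m$, then $x^\alpha=0$.
\end{lem}
\proof
The last assertion is Bott's vanishing theorem for foliated bundles in codimension $m$.
Up to sign, $x_a$ is the class of the central extension by $\Z$ in which $\varphi_a$ itself is
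remembered. Its commutator pairing is the evaluation of linear forms on vectors.
Hence $x_a$ restricts to $\pm\sum_i du_i\wedge d\xi_{a,i}$ in $H^2(V,\R)=\Lambda^2V^*\otimes\R$,
where $u_i,\xi_{a,i}$ are the coordinates on $V$.
The monomials of degree at most $m$ in these forms are non-zero and have different multidegrees
in $\xi_1,\dots,\xi_n$. So they are independent. They span a trivial subrepresentation of a
rational representation of $SL(m,\Q)$, and therefore a direct summand.

The Hochschild--Serre spectral sequence of $SL(m,\Q)\ltimes V$ degenerates, because
multiplication of $V$ by $2$ acts on its $j$-th row by $2^j$.
By Borel/Yang \cite{by} the map $H^*_c(SL(m,\R),\R)\to H^*(SL(m,\Q),\R)$ is an isomorphism.
Its source contains the exterior algebra on the $\bar h_i$ with $3\le i\le m$ odd.
The lemma follows. \hB

\noindent{\it Proof of Theorem \ref{main2}.}\quad
Let $Y\to BH$ be a map from a closed manifold. The associated $\R^q$-bundle has a foliation of
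codimension $q$. The subbundle $Z$ with fibre $\R^m\times0$ is a union of leaves and a
deformation retract. The derivatives of elements of $H$ are block diagonal along $\R^m\times0$.
Thus over $Z$ the normal bundle, with its flat connection along the leaves, is the sum of the flat
bundle defined by $g$ and the $L_a$.

On each $L_a$ we choose a unitary extension of the leafwise connection, and we use it in both the Bott
connection and the metric connection. On the first summand we use the flat connection and a metric
connection, respectively. These connections extend from $Z$ to the whole bundle.
Let $\bar c_{2j}$ be the $j$-th elementary symmetric function of $x_1^2,\dots,x_n^2$, up to the
normalizing constant. By the product formula the class of $h_Ic_J$ is the pull-back of
$$\bar c_J\prod_{i\in I}(\bar h_i+\bar h_{i-2}\bar c_2+\bar h_{i-4}\bar c_4+\dots)\in H^*(H,\R)\ .$$
The term of highest degree in the $\bar h_i$ is $\bar h_I\bar c_J$.
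By Lemma \ref{inj} these classes are independent. Since closed manifolds detect real cohomology,
this proves the first assertion.

For $q\ge7$ we take $n=1$. Let $k$ be the largest odd and $2j$ the largest even number not
exceeding $m=q-2$. Then $k+2j=2q-5>q+1$, so $h_kc_2^j$ is rigid.
It is non-zero for a Haefliger structure on some closed manifold $Y$.
If the torus $T$ has large dimension, then the normal bundle embeds into the tangent bundle of
$Y\times T$. By Thurston \cite{thurston} every Haefliger structure of codimension at least two with
this property is homotopic to a foliation. \hB

\section{The group $G$ and its cocycles}\label{group}

Let $G$ be the group of smooth families $g=(g_t)_{t\in P}$ of diffeomorphisms of $\R$ which
are the identity outside a compact interval. The product is $gh:=h\circ g$.
For a diffeomorphism $\phi$ we write $\phi_*g:=\phi\circ g\circ\phi^{-1}$.
The Lie algebra of $G$ is $\g:=C_c^\infty(P\times\R)$ with $[X,Y]=XY'-X'Y$.
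A prime denotes the derivative in $x\in\R$, and supports always refer to $x$.

For $g_i\in G$ put $\ell_i:=\log g_i'$. We define cochains with values in $C^\infty(P)$ by
\begin{eqnarray*}
B(g_0,g_1,g_2)&:=&\int_\R\det(1,\ell_i,\ell_i')_{0\le i\le2}\,dx\ ,\\
F(g_0,g_1,g_2,g_3)&:=&\int_\R\det(1,\ell_i,\ell_i',\dot\ell_i)_{0\le i\le3}\,dx\ .
\end{eqnarray*}

\begin{lem}\label{geom}
$B$ and $F$ are invariant cocycles. A homomorphism $y:\pi_1(Y)\to G$, where $Y$ is a closed
oriented three-manifold, defines a family of foliations of $Y\times S^1$ transverse to the circles.
For this family $\flk$ is a universal non-zero multiple of $\langle F,y_*[Y]\rangle$.
\end{lem}
\proof
The integrands satisfy the cocycle identity, since each determinant has a column of ones.
Replacing $g_i$ by $g_i\circ h$ replaces $\ell_i$ by $\ell_i\circ h+\log h'$.
Column operations and the substitution rule show invariance.

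We embed $\R$ into $S^1$ and form the suspension of $y$. It is a circle bundle over $Y\times P$
with contractible structure group, hence trivial. Let $(\lambda_i)$ be a partition of unity on $Y$
subordinate to flat trivializations. In terms of a local transverse coordinate $x$ their fibre
coordinates are $g_i(t,x)$. The form $\tilde\eta:=\sum\ell_i\,d\lambda_i$ does not depend on the
choice of $x$. For fixed $t$ it restricts to a form $\eta_t$ belonging to
$\omega_t=\exp(\sum\lambda_i\ell_i)\,dx$.

Write $\tilde\eta=\eta+f\,dt$ on $Y\times S^1\times P$. Since $(d\eta_t)^2=0$, the integral of
$\tilde\eta\wedge(d\tilde\eta)^2$ over $Y\times S^1$ is $\pm2\,\flk\,dt$. On the other hand
$$\tilde\eta\wedge(d\tilde\eta)^2=\pm2\sum_{i,j,k}\ell_i\ell_j'\dot\ell_k\,
d\lambda_i\wedge d\lambda_j\wedge d\lambda_k\wedge dx\wedge dt\ .$$
Integration in $x$ gives a form pulled back from the nerve of the covering.
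Its integral over a three-simplex is $\pm\frac13F\,dt$. \hB

Let $\cD$ be the van Est map, which differentiates group cochains at the identity.
Up to non-zero constants $\cD B$ and $\cD F$ are
$$\beta(X,Y):=\int X'Y''dx,\qquad
\varphi(X_1,X_2,X_3):=\int\det(X_i',X_i'',\dot X_i')_{1\le i\le 3}\,dx\ .$$
If $\chi\in C_c^\infty(\R)$ equals $1$ near the support of $X$, then
\begin{equation}\label{perf}2X=[\chi,xX]-[x\chi,X]\ .\end{equation}
For every $\chi\in C_c^\infty(\R)$ we have
\begin{equation}\label{cyc}
[x^3\chi,\chi]-3[x^2\chi,x\chi]=0,\quad
\beta(x^3\chi,\chi)-3\beta(x^2\chi,x\chi)=3\int\chi^2dx\ .\end{equation}

For $u\in\g$ let $\|u\|_r$ be the $C^r$-norm of $(u,u',u'',u''')$ on $P\times\R$.
For $g\in G$ we put $\|g\|_r:=\|g-\id\|_r$.
Let $\hat G=G\times C^\infty(P)$ be the central extension defined by $B$, with
$\|(g,\sigma)\|_r:=\|g\|_r+\|\sigma\|_{C^r}$.
These norms satisfy the usual interpolation inequalities (see \cite{hamilton}).
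Together with the chain rule they give, in $G$ and in $\hat G$,
\begin{equation}\label{tame}
\begin{array}{rcl}
\|gh\|_r&\le&\|g\|_r+\|h\|_r+C_r(\|g\|_1\|h\|_r+\|g\|_r\|h\|_1)\ ,\\[1mm]
\|g^{-1}\|_r&\le& C_r\|g\|_r\ .
\end{array}\end{equation}
Here $r\ge1$, the norms $\|g\|_1,\|h\|_1$ are small, and the supports lie in a fixed interval.
Moreover $\|ghg^{-1}\|_2\le C\|h\|_2$ if $\|g\|_3$ and $\|h\|_2$ are small.

The important feature of the next lemma is that no derivatives are lost.

\begin{lem}\label{comm}
There are $n_0$, $D_0\ge1$, $\delta_0>0$ and constants $C_r$ with the following property.
Let $0<\delta\le\delta_0$, and let $f\in\hat G$ be supported in $[-1,1]$ with $\|f\|_2\le\delta^2$.
Then $f$ is a product of $n_0$ commutators of elements $g\in\hat G$ which are supported in
$[-D_0,D_0]$ and satisfy
$$\|g\|_r\le C_r(\delta+\delta^{-1}\|f\|_r),\quad r\ge2\ .$$
\end{lem}
\proof
Let $A$ be large. We take a partition of unity $\chi_1,\dots,\chi_L$ on $[-1,1]$, $L\le20A$,
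subordinate to intervals of length $1/(2A)$.
Let $e_l$ be the time-one map of a compactly supported vector field on $\R$ which near the $l$-th
interval is affine of slope $A$ and maps this interval onto $[-\frac14,\frac14]$.
Let $h=(\id+X,\sigma)\in\hat G$ be small and supported in $[-1,1]$.
We put $k_l:=(\id+(\chi_1+\dots+\chi_l)X,0)$ for $0\le l<L$, and $k_L:=h$.
With $h_l:=k_{l-1}^{-1}k_l$ we have $h=h_1\cdots h_L$. Define
$$\Psi(h):=(e_{1*}h_1)\cdots(e_{L*}h_L)=:(\id+w,\tau)\ .$$
This element is supported in $[-\frac12,\frac12]$.

Let $v$ be the convolution of $w$, in $x$ only, with a smooth probability density supported in
$[-\lambda,\lambda]$, $\lambda<\frac14$. By (\ref{perf}) and (\ref{cyc}) we can write
$(v,\tau)=\sum_{i=1}^4[X_i,Y_i]$ in the Lie algebra of $\hat G$.
Here all fields are supported in $[-1,1]$, the $X_i$ are fixed, and the $Y_i$ depend linearly on
$(v,\tau)$, pointwise in $t$. We put
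$$Q(h):=\prod_i[\exp(\delta X_i),\exp(\delta^{-1}Y_i)],\qquad
\Theta(u):=\Psi(fu)\,Q(fu)^{-1}\ .$$
The map $\Theta$ is defined on the $u\in\hat G$ supported in $[-1,1]$ with
$\|u\|_2\le\delta^{3/2}$, and $\Theta(u)$ is supported in $[-1,1]$. We look for a fixed point.

For $u=(\id+X,\sigma)$ let $|u|_{a,b}:=\sup|\partial_t^a\partial_x^bX|$ and
$\low_a(u):=\sup|\partial_t^a\sigma|+\max_{b\le2}|u|_{a,b}$.
With a constant $A_1$ to be chosen we define
$$\nu_{a,3}:=|\cdot|_{a,3}+A_1\low_a,\qquad \nu_{a,b}:=|\cdot|_{a,b}\quad(b>3)\ .$$
The pairs $(a,b)$, $b\ge3$, are ordered first by $r:=a+b-3$ and then by $a$.
We call a term {\it lower} if it is bounded by $C_{a,b}$ times the sum of $\|f\|_r$ and the
$\nu_{a',b'}(u)$ for earlier pairs, with $C_{a,b}$ independent of $\delta$. We claim that
\begin{equation}\label{contr}
\nu_{a,b}(\Theta(u))\le\tfrac12\nu_{a,b}(u)+\mbox{lower terms}\ .\end{equation}

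We expand by the chain rule and count orders of derivatives as in $\|\cdot\|_r$.
The orders $r_i\ge1$ which occur in one product satisfy $\sum(r_i-1)\le r-1$.
If all of them are less than $r$, then the product is lower, by interpolation between
$\|\cdot\|_2$ and $\|\cdot\|_{r-1}$.
A product is also lower if its factor of order $r$ has fewer than $a$ derivatives in $t$.
The remaining terms contain $\partial_t^au$ or one of its $x$-derivatives, with coefficients
bounded independently of $a$.
The coefficient of $\partial_t^a\partial_x^bX$ in $\partial_t^a\partial_x^bw$ is at most
$LC^bA^{1-b}$ with an absolute constant $C$. We fix $A$ such that this is at most $1/12$ for all
$b\ge3$. Modulo lower terms we obtain
$$|w|_{a,b}\le\tfrac1{12}|u|_{a,b}\quad(b>3),\qquad
|w|_{a,3}\le\tfrac1{12}|u|_{a,3}+C_0\,\low_a(u)\ ,$$
where $C_0$ depends only on $A$.
All $x$-derivatives of $\partial_t^av$ are controlled by $|w|_{a,0}$.
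So for $b>3$ the derivatives of $Q$ contribute only lower terms and a factor at most $2$ in front of
$|w|_{a,b}$. This gives (\ref{contr}) for $b>3$.

Let $b=3$. We have $\delta^{-1}Y_i=O(\delta^{1/2})$. Expansion of the commutators shows that
$\Theta(u)$ differs from $(\id+w-v,0)$ by a remainder whose $\nu_{a,3}$ is at most
$C(A_1,\lambda)\delta^{1/2}\nu_{a,3}(u)$, up to lower terms. Furthermore
$$\nu_{a,3}(\id+w-v,0)\le(2+C\lambda A_1)|w|_{a,3}\ .$$
We choose $A_1:=12C_0$, then $\lambda$ with $C\lambda A_1\le1$, and finally $\delta_0$.
This proves (\ref{contr}).

By (\ref{contr}) we can recursively choose $\kappa_{a,b}\le C_{a,b}\|f\|_r$ such that $\Theta$
preserves the set defined by the inequalities $\nu_{a,b}(u)\le\kappa_{a,b}$.
For small $\delta$ this set lies in the domain of $\Theta$.
It is convex and $C^\infty$-compact. The Schauder--Tychonoff theorem gives $u=\Theta(u)$ with
$\|u\|_r\le C_r\|f\|_r$. We put $h:=fu$.

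It remains to eliminate the large elements $e_l$. Let $n:=\lceil1/\delta\rceil$, and let $\mu_l$ be
the time-$1/n$ map of the flow defining $e_l$. We put $h_l^{(i)}:=(\mu_l^i)_*h_l$ and
$g_l:=h_l^{(0)}\cdots h_l^{(n-1)}$. Since $n\|f\|_1\le2\delta$, repeated use of (\ref{tame}) gives
$\|g_l\|_r\le C_rn\|f\|_r$. We have $e_{l*}h_l=g_l^{-1}h_l\,(\mu_{l*}g_l)$, and therefore
$$f=hu^{-1}=h_1\cdots h_L\ Q(h)\ \Big(\prod_{l=1}^L g_l^{-1}h_l\,(\mu_{l*}g_l)\Big)^{-1}\ .$$
This is a fixed word in elements which satisfy the asserted estimates, and all its exponent sums
vanish. Hence it is a fixed product of commutators of words. \hB

\section{Lie algebra cohomology and nilpotent quotients}

We obtain uniform estimates by working in groups of families.
Let $\cI$ be a set with functions $\e\in(0,1)$, $N\ge1$ and $b_r\ge N^r$ $(r\ge0)$ on it. Put
$$\cI_\rho:=\{\e\le\rho,\ N\le\e^{-\rho}\}\subset\cI\ .$$
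A {\it family} is a map from some $\cI_\rho$ to $\g$, $G$ or $C^\infty(P)$, with supports in one
compact interval in the first two cases. We identify families which agree on a smaller $\cI_\rho$.
The estimates below are required for all $r$ on one $\cI_\rho$, with constants depending on $r$.

For $K\ge0$ let $\g_K$ consist of the families $X$ with $\|X\|_r=O(\e^aN^r)$ for some $a>K$.
Define $\s_K$ in the same way for $C^\infty(P)$, and put $G_K:=\id+\g_K$.
Every fixed power of $N$ is absorbed by lowering $a$ and $\rho$.
Thus $\g_K$ is closed under differentiation, and $[\g_K,\g_{K'}]\subset\g_{K+K'}$.
We regard $\g_0$ as a Lie algebra over $\Q$, and all its chains and cochains are algebraic over $\Q$.
Inserting factors $s=\e^\delta$ and $s^{-1}$ into (\ref{perf}), with $\delta>0$ small, we see that
$\g_K=[\g_0,\g_K]$. Similarly every element of $\g_0$ is a product of two functions in $\g_0$.

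\begin{lem}\label{forms}
Let $\omega$ be a $\Q$-bilinear form on $\g_0$. If $\omega$ is invariant under $\g_0$, or under
the polynomial vector fields $\Q[x]$, then $\omega=0$.
\end{lem}
\proof
Let $U$ run through the acting algebra, and put
$$b(U,X,Y):=\omega([U,X],Y)=-\omega(X,[U,Y])\ .$$
We number the arguments $0,1,2$. Let $u_{ij}$ be multiplication of the $i$-th argument by $x$ minus
multiplication of the $j$-th argument by $x$.
Put $\omega_0:=\omega$ and $\omega_{k+1}(X,Y):=\omega_k(xX,Y)-\omega_k(X,xY)$. Then
$$u_{01}b=-2\omega(UX,Y),\qquad u_{02}b=2\omega(X,UY)\ .$$
Hence $u_{02}^2b=0$, and $u_{02}^2u_{01}b=0$ gives $\omega_2=0$.
The identity $u_{12}b=u_{02}b-u_{01}b$ reads
$$\omega(UX,Y)+2\omega(X,UY)=\omega_1([U,X],Y)\ .$$
Applying $u_{02}$ we get $\omega_1(UX,Y)=-\omega_1(UX,Y)$, so $\omega_1=0$.
Thus $\omega(UX,Y)=-2\omega(X,UY)$. The same argument for the transposed form gives
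$\omega(X,UY)=-2\omega(UX,Y)$. It follows that $\omega=0$. \hB

\begin{lem}\label{lie}
The map $\beta:H_2(\g_0/\g_K)\to\s_0/\s_K$ is injective.
\end{lem}
\proof
Let $\omega$ be a $\Q$-valued two-cocycle on $\g_0$.
We first show that it is cohomologous to $\theta\circ\beta$ for a linear form $\theta$ on $\s_0$.

For $s=\e^\delta$ the symmetric form $\omega(sX,Y)-\omega(X,sY)$ is invariant.
One sees this by subtracting the cocycle identities for $(sX,Y,U)$ and $(X,sY,U)$.
By Lemma \ref{forms} it vanishes.
By (\ref{perf}) and the cocycle identity, $\omega$ vanishes on families supported in disjoint compact
sets. For $U\in\Q[x]$ we can therefore define $\omega(U,X):=\omega(s\chi U,s^{-1}X)$, where
$\delta$ is small and $\chi=1$ near the support of $X$. This does not depend on the choices.
The cocycle identity holds for all triples with at least one member in $\g_0$.

The map $X\mapsto[1,X]=X'$ is injective. After subtracting a coboundary we may thus assume
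$\omega(1,\cdot)=0$. Then $\omega(x,X')=0$, so $\omega(x,X)$ depends only on $\int X\,dx\in\s_0$.
Since $\int[x,X]\,dx=-2\int X\,dx$, a further coboundary makes $\omega(x,\cdot)=0$ as well.

Let $k\ge2$ and assume $\omega(x^{k-1},\cdot)=0$. The cocycle identity for $(1,x^k,X)$ gives
$\omega(x^k,X)=\theta_k(\int X\,dx)$, and the one for $(x,x^k,X)$ gives $(k-3)\theta_k=0$.
We have $\beta(x^k,X)=0$ for $k\le2$ and $\beta(x^3,X)=6\int X\,dx$.
After subtracting $\frac16\theta_3\circ\beta$ we conclude by induction that $\omega(U,\cdot)=0$ for all
$U\in\Q[x]$. Then $\omega$ is invariant under $\Q[x]$, and it vanishes by Lemma \ref{forms}.

Thus $\beta$ is injective on $H_2(\g_0)$.
Since $\g_K=[\g_0,\g_K]$, every cycle of $\g_0/\g_K$ lifts to a cycle of $\g_0$.
Suppose that the value of $\beta$ on the lift lies in $\s_K$.
By (\ref{cyc}) we can cancel this value by a cycle in $\g_0\wedge\g_K$.
The resulting lift is a boundary. \hB

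We use the following form of the theorems of Nomizu and van Est
(see \cite{nomizu,pickel,fuks}). For a finite-dimensional nilpotent Lie algebra $\mathfrak n$ over $\Q$
and $k\ge1$ there is a natural isomorphism $H_k(\exp\mathfrak n)\cong H_k(\mathfrak n)$.
Under this isomorphism a polynomial group cocycle $c$ corresponds to a universal non-zero multiple of
$\cD c$.

\begin{lem}\label{nil}
We have $H_k(G_0/G_K)\cong H_k(\g_0/\g_K)$ for $k\ge1$.
The cocycles $B,F$, with values in $\s_0/\s_K$, correspond to non-zero multiples of $\beta,\varphi$.
In particular $B$ is injective on $H_2(G_0/G_K)$.
\end{lem}
\proof
On $(\Q x\oplus\g_0)/\g_K$ the group $G_0$ acts by composition and $\g_0$ acts by derivations.
The kernels are $G_K$ and $\g_K$. A finitely generated subalgebra of $\g_0$ lies in some $\g_a$ with
$a>0$, and so it acts nilpotently.
By Taylor's formula the time-one map of $X\in\g_a$ acts by the exponential series.
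This map agrees with $\id+X$ modulo $G_{2a}$. Successive approximation now shows that
$G_0/G_K=\exp(\g_0/\g_K)$.
Again by Taylor's formula, $B$ and $F$ are polynomial in exponential coordinates modulo $\s_K$.
We pass to the direct limit over the finite-dimensional subalgebras and apply Lemma \ref{lie}. \hB

For $K>0$ let $T_K$ be the set of families in $G$ with
$$\|g\|_2=O(\e^K),\qquad\|g\|_r=O(\e^{-C}b_r)$$
for some $C$ {\it independent of $r$}.
By (\ref{tame}) and the estimate following it, $T_K$ is a group which is normalized by $G_0$.
It contains $G_K$.

Put $\gamma:=2n_0+1$. We fix a closed oriented surface $\Sigma$ of genus $\gamma$, and a cycle of the
bar complex of $\pi_1(\Sigma)$ representing its fundamental class.
For a homomorphism $z$ defined on $\pi_1(\Sigma)$ let $[z]$ be the image of this cycle.
We call $z$ a {\it relation} if $B([z])=0$.

\begin{lem}\label{split}
The map $H_1(T_K)\to H_1(T_{K/2})$ is zero. A class in $H_2(T_K)$ on which $B$ vanishes becomes a sum of
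classes of relations in $H_2(T_{K/2})$.
\end{lem}
\proof
We rescale the support and apply Lemma \ref{comm} at each index, with $\delta$ a constant multiple of
$\e^{K/2}$. This gives the first assertion.

We represent the class by an identity $\prod_i[a_i,b_i]=1$ in $T_K$.
Since $B$ vanishes on the class, the identity holds for the lifts to $\hat G$.
The partial products $p_i\in\hat G$ satisfy the estimates which define $T_K$.
By Lemma \ref{comm} each $p_i$ is a product $W_i$ of $n_0$ commutators of lifts of elements of $T_{K/2}$.
We take the first and the last $W_i$ to be trivial.
The identities $W_{i-1}[a_i,b_i]W_i^{-1}=1$ have genus $\gamma$ and hold in $\hat G$. So they define
relations. By Hopf's formula their classes add up to the given class. \hB

\section{Filling small cycles}

If $y$ is a homomorphism to $G$ from a group with a fixed finite generating set, then $\|y\|_r$
denotes the maximum of $\|\cdot\|_r$ over the images of the generators.
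We fix smoothing operators $S_N$, $N\ge1$, from functions supported in $[-1,1]$ to functions supported
in $[-2,2]$, such that
$$\|S_Nu\|_r\le C_rN^r\|u\|_0,\qquad\|u-S_Nu\|_2\le C_rN^{2-r}\|u\|_r\quad(r\ge2)\ .$$
We put $S_N(\id+u):=\id+S_Nu$.

\begin{lem}\label{step}
There are positive constants $\rho\le1$, $c\le1$, $D\ge2$, $C$, $C_r$, a finitely presented group $\pi$, and
homomorphisms $j_0,\dots,j_M:\pi_1(\Sigma)\to\pi$ with $[j_0]$ homologous to $\sum_{i\ge1}[j_i]$,
such that the following holds.
Let $\e\le\rho$ and $1\le N\le\e^{-\rho}$. Let $z$ be a relation in $G$, supported in $[-1,1]$, with
\begin{equation}\label{tail}\|z\|_0\le\e,\qquad\|z-S_Nz\|_2\le\e^{13}\ .\end{equation}
Then there is a homomorphism $y:\pi\to G$, supported in $[-D,D]$, such that $y\circ j_0=z$, all
$y\circ j_i$ are relations, and
$$\|y\|_2\le C\e^c,\qquad \|y\circ j_i\|_2\le C\e^3\quad(i\ge1)\ ,$$
$$\|y\|_r\le C_r\e^{-C}(N^r+\|z\|_r)\ .$$
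\end{lem}
\proof
Let $\cI$ be the set of all triples $(\e,N,z)$ satisfying (\ref{tail}), and put
$b_r:=N^r+\|z\|_r$. Let $a$ be the image of a generator under the tautological family $z$.
Then $S_Na\in G_0$ and $(S_Na)^{-1}a\in T_{13}$.
By interpolation $G_0\cap T_{13}\subset G_{12}$.
Hence the $S_Na$ define a homomorphism $\bar z:\pi_1(\Sigma)\to G_0/G_{12}$.

A representative of $B([\bar z])$ in $\s_0$ differs from $B([z])=0$ by $O(\e^{13})$ in the supremum norm.
By interpolation it lies in $\s_{12}$. So $[\bar z]$ is a boundary by Lemma \ref{nil}.
It follows that the class of $z$ vanishes in $H_2(G_0T_{12}/T_{12})$.

In the Hochschild--Serre spectral sequence for $T_{12}\subset G_0T_{12}$, this class therefore has a component in
$E^\infty_{1,1}$, a subquotient of $H_1(G_0T_{12}/T_{12},H_1(T_{12}))$.
By Lemma \ref{split} this component vanishes when $T_{12}$ is replaced by $T_6$.
Thus the class of $z$ in $H_2(G_0T_6)$ comes from $H_2(T_6)$.
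Again by Lemma \ref{split}, $[z]$ is homologous in $G_0T_3$ to a sum of cycles of relations in $T_3$.

This homology holds already in a finitely presented group $\pi$ mapping to $G_0T_3$.
It involves finitely many families and finitely many identities.
These identities, and the estimates for the families, hold on a common set $\cI_\rho$.
We obtain $y$ by evaluating at the index $(\e,N,z)$. \hB

\begin{prop}\label{fill}
There are $R$, $C$ and $\e_*>0$ with the following property.
Let $z$ be a relation in $G$, supported in $[-1,1]$, with $\|z\|_R\le\e_0\le\e_*$.
Then $[z]=\partial W$ for a finite chain $W$ of $G$ with $\sup_P|F(W)|\le C\e_0^{c/2}$.
\end{prop}
\proof
We iterate Lemma \ref{step}. Put $\e_d:=\e_0^{2^d}$.
For the words $w$ of length $d$ in the letters $1,\dots,M$ we construct relations $z_w$, supported in
$[-1,1]$, with $\|z_w\|_0\le\e_d$. We start with $z_\emptyset:=z$.
Let $N_d$ be the least positive integer such that (\ref{tail}) holds with $\e=\e_d$ for all these $z_w$.
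Let $y_w$ be given by Lemma \ref{step}, and define $z_{iw}$ by
$$y_w\circ j_i=D_*z_{iw}\ ,$$
where $D$ acts by dilation. For small $\e_*$ we have $\|z_{iw}\|_0\le\e_d^2$.
The numbers $\mu_d(r):=1+\max_{|w|=d}\|z_w\|_r$ satisfy
\begin{equation}\label{rec}
\mu_{d+1}(r)\le C_r\e_d^{-C}(N_d^r+\mu_d(r))\ .\end{equation}

We must check that $N_d\le\e_d^{-\rho}$. Fix $R$ with $\rho R\ge4(C+16)$.
Assume that $\mu_d(R)\le\e_d^{-3\rho R/4}$, which is true for $d=0$.
For $N=\lfloor\e_d^{-\rho}\rfloor$ we obtain
$$\|z_w-S_Nz_w\|_2\le C_R\e_d^{\rho R/4-2\rho}\le\e_d^{13}\ .$$
Hence $N_d\le\e_d^{-\rho}$, and (\ref{rec}) gives
$\mu_{d+1}(R)\le2C_R\e_d^{-C-\rho R}\le\e_{d+1}^{-3\rho R/4}$. So the construction continues for all $d$.

Let $\bar n$ and $\bar m(r)$ be the upper limits of $\log N_d/|\log\e_d|$ and of
$\log\mu_d(r)/|\log\e_d|$. By (\ref{rec}) they are finite, and
$2\bar m(r)\le C+\max(r\bar n,\bar m(r))$. Thus $\bar m(r)\le C+r\bar n/2$.
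The minimality of $N_d$ gives $(r-2)\bar n\le13+\bar m(r)$.
Letting $r\to\infty$ we find $\bar n=0$, and hence $\bar m(r)\le C$ for all $r$.
Therefore $\|y_w\|_r=O(\e_d^{-2C-1})$ for all $r$. By interpolation
\begin{equation}\label{decay}\|y_w\|_r=O(\e_d^{c/2})\quad\mbox{for all }r\ .\end{equation}

Now we combine all $y_w$ into one homomorphism.
Let $\iota:\R\to(-2,2)$ be an odd diffeomorphism which is the identity on $[-1,1]$ and equals $2-1/x$
for large $x$. Put $J_0:=[-4D_0,4D_0]$.
We choose increasing affine maps $\theta_1,\dots,\theta_M$ such that the $\theta_i(D_0J_0)$ are disjoint
subintervals of $(2D_0,4D_0)$. Define
$$\theta_\emptyset:=\id,\qquad\theta_{iw}:=\theta_i\circ\theta_w,\qquad
\phi_w(x):=\theta_w(\iota(D^{|w|}x))\ .$$
The images of the $\phi_w$ are disjoint subintervals of $J_0$.
We have $\|\phi_{w*}y_w\|_r\le C_r^{|w|+1}\|y_w\|_r$.
By (\ref{decay}) the product
$$y:=\prod_w\phi_{w*}y_w:\ \pi\to G$$
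converges in every norm. Moreover $\|y\|_2\le C\e_0^c$, with $C$ independent of $z$.
Put $Z_i:=y\circ j_i$. By construction $\theta_{i*}Z_i=\prod_w\phi_{iw*}z_{iw}$ for $i\ge1$. Thus
\begin{equation}\label{self}Z_0=z\cdot\prod_{i=1}^M\theta_{i*}Z_i\ ,\end{equation}
and the factors have disjoint supports.

We write $\approx$ between two cycles if their difference bounds a chain on which
$|F|\le C\e_0^{c/2}$. Applying $y$ to a fixed chain of $\pi$ we get
$$[Z_0]\approx\sum_{i\ge1}[Z_i]\ .$$
Next, $\theta_i$ agrees on $J_0$ with a fixed element of $G$.
In the standard chain homotopy for the conjugation by this element, every three-simplex has bounded
vertices, two of which are $O(\e_0^c)$-close. Hence $[Z_i]\approx[\theta_{i*}Z_i]$.

Finally we apply the K\"unneth formula to the diagonal of $\Sigma^{M+1}$.
By (\ref{self}) it gives
$$[Z_0]\approx[z]+\sum_{i\ge1}[\theta_{i*}Z_i]+\sum\pm([a|b]-[b|a])\ .$$
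The last sum has a fixed number of terms, and in each term $a$ and $b$ are images of generators under
different factors of (\ref{self}).
By Lemma \ref{comm} and the choice of the $\theta_i$, the element $a$ is a product of $n_0$ commutators of
elements of norm $\|\cdot\|_2=O(\e_0^{c/2})$ whose supports are disjoint from that of $b$.
Thus $[a|b]-[b|a]\approx0$. Comparing the two expressions for $[Z_0]$ we obtain $[z]\approx0$. \hB

\section{Computations for the circle}\label{circle}

In this section we prove Theorem \ref{main1}.
We take $\cI:=(0,1)$ with coordinate $\e$, and $N=b_r=1$.
Let $\chi\in C_c^\infty(\R)$ be non-negative and non-zero, and put $a(t):=\cos2\pi t$, $b(t):=\sin2\pi t$.
Consider the chain
$$\xi:=\sum_{i,j=0}^2(-1)^{i+j}\binom2i\binom2j\
\e x^{4-i-j}\chi\wedge\e ax^i\chi\wedge\e bx^j\chi\ \in\Lambda^3\g_0\ .$$

\begin{lem}\label{xi}
$\xi$ is a cycle, and $\varphi(\xi)=-24\pi\e^3\int\chi^3dx$.
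\end{lem}
\proof
We have $[x^k\chi,x^l\chi]=(l-k)x^{k+l-1}\chi^2$.
So for fixed $j$ the bracket of the first two factors is affine in $i$, and the sum over $i$ vanishes.
The bracket of the first and the third factor is treated in the same way.
The bracket of the last two factors is antisymmetric in $i,j$. Thus $\partial\xi=0$.

The coefficients of $\xi$ are those of $\Pi:=(x_0-x_1)^2(x_0-x_2)^2$.
In $\varphi(\xi)$ only those terms survive in which all four $x$-derivatives fall on $\Pi$. We have
$$\partial_0\partial_1^2\partial_2\Pi=\partial_0\partial_1\partial_2^2\Pi=-4,\qquad
\partial_0^2\partial_1\partial_2\Pi=8\ .$$
Expanding the determinant we obtain $\varphi(\xi)=-12\e^3(a\dot b-\dot ab)\int\chi^3dx$. \hB

Fix $K\ge64/c$. By Lemmas \ref{nil} and \ref{xi} there is a class in $H_3(G_0/G_K)$ on which $F$ takes
the value $\kappa\e^3$ modulo $\s_K$, with a constant $\kappa\ne0$.
We map this class to $H_3(G_0T_K/T_K)$.
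Its Hochschild--Serre differential $d^2$ lies in $H_1(G_0T_K/T_K,H_1(T_K))$.
By Lemma \ref{split} the differential vanishes when $T_K$ is replaced by $T_{K/2}$.
The class then becomes transgressive.
This means that it is represented by a three-chain $W_0$ of $G_0T_{K/2}$ whose boundary is a chain of
$T_{K/2}$. Changing the arguments of $F$ by elements of $T_{K/2}$ changes its value by $O(\e^{K/2})$.
Hence
$$F(W_0)=\kappa\e^3+O(\e^4)\ ,$$
uniformly on $P$.

Since $B$ is a cocycle, $B(\partial W_0)=0$.
By Lemma \ref{split} we can add a chain of $T_{K/4}$ to $W_0$ such that
$\partial W_0=\sum_i[z_i]$ with finitely many relations $z_i$ in $T_{K/4}$.
This does not affect the formula for $F(W_0)$.
Because $b_r=1$, interpolation gives $\|z_i\|_R=O(\e^{K/8})$.
After conjugation by a fixed dilation, which preserves $B$ and $F$, the $z_i$ are supported in $[-1,1]$.

We now evaluate all families at a small value of $\e$.
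Proposition \ref{fill} provides chains $W_i$ of $G$ with $\partial W_i=[z_i]$ and
$F(W_i)=O(\e^{cK/16})=O(\e^4)$. Then $W_0-\sum_iW_i$ is a cycle on which $F$ equals
$\kappa\e^3+O(\e^4)$. This proves the next lemma.

\begin{lem}
There is a class in $H_3(G)$ on which $F$ is a nowhere vanishing function on $P$.
\end{lem}

Every three-dimensional integral homology class is represented by a closed oriented manifold, which can be
taken to be connected. Theorem \ref{main1} now follows from Lemma \ref{geom}. \hB

\section{Concluding remarks}

\begin{enumerate}
\item In \cite{bunke} Bunke constructs continuous classes of diffeomorphism groups from higher analytic
torsion, contrasts them with Bott's local cocycles \cite{bott}, and detects his class for the circle on
$SL(2,\R)$. The cocycles $B$ and $F$ are of Bott's type. Our cycle for $F$ is not obtained from a
finite-dimensional subgroup.

\item Characteristic classes of deformations go back to Gelfand/Feigin/Fuks \cite{gff}. The class $\flk$
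was studied further in \cite{fuks,lodder,kotschick}. Asuke found non-zero values for transversely
holomorphic foliations \cite{asuke}; see \cite{asuke2} for the recent state of the theory.

\item The number $\flk(t)$ is a cobordism invariant of families. So the family of Theorem \ref{main1}
does not bound a smooth family of foliations over any interval of parameters.
By the proof of Lemma \ref{geom} it defines a foliation of $Y\times S^1\times P$ of codimension two which
has non-zero Godbillon--Vey number, although its leaves lie in the fibres over $P$.

\item Rigid classes were introduced by Heitsch \cite{heitsch}. Hurder proved non-triviality of rigid
classes for framed real foliations \cite{hurder1} and for holomorphic foliations \cite{hurder2}.
Theorem \ref{main2} concerns the unframed real case. The gain comes from using the same $m$ transverse
directions twice, for the Borel classes and for the curvature of the Poincar\'e bundles $L_a$.

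\item Several ideas in the proof of Theorem \ref{main1} are borrowed.
The dilation and the fixed point argument in Lemma \ref{comm} follow Mather and Epstein
\cite{mather2,epstein}. Decompositions into commutators which are smooth or local, without the estimate
needed here, are given in \cite{hrt,em}.
Lemma \ref{lie} is a non-unital version of a theorem of Skryabin \cite{skryabin}.
The iteration in Proposition \ref{fill} is of Nash--Moser type.
Infinite repetition on disjoint intervals goes back to Mather \cite{mather1}, and Tsuboi applied it to
smooth two-cycles \cite{tsuboi1}.
The closest published result to Proposition \ref{fill} that we know is Tsuboi's theorem \cite{tsuboi2}:
in a class of lower regularity, a foliation with zero Godbillon--Vey number is cobordant to a limit of
null-cobordant foliations.

\item We have not shown that the whole map $H^*(WO_q)\to H^*(B\Gamma_q,\R)$ is injective.
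Are there non-zero rigid classes in which an odd Chern class occurs? Is $h_3c_2$ non-zero in codimension three?
\end{enumerate}

\end{document}
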